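\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\sR}{\mathsf R}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inn}{\mathrm{in}}

\begin{document}

\title[Multi-dipole solutions for the gSQG equation]{Global smooth multi-dipole solutions for the generalized surface quasi-geostrophic equation}
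\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interaction of slow traveling vortex pairs (dipoles) for the generalized surface quasi-geostrophic (gSQG) equation in the range $0<s\le1$, which includes the SQG and Euler equations. First, we prove that every finite family of smooth slow dipoles with distinct velocities is the asymptotic state of a compactly supported $C^\infty$ solution that exists for all large times. No symmetry is imposed, and the monotone core profiles can be prescribed freely. Second, we prove that this solution is unique in a class of bounded weak solutions with confined cores, without assuming any rate of convergence. Finally, we show that every motion of point vortices that scatters into dipoles is desingularized by global smooth solutions, uniformly on the time interval $[0,\infty)$.
\end{abstract}

\maketitle

{\small{\bf Keywords:} The gSQG equation; Multi-soliton solutions; Global smooth solutions; Uniqueness; Point vortices.

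{\bf 2020 MSC} Primary: 76B47; Secondary: 35Q35, 35B40, 35A02.}

\section{Introduction and Main results}\label{sec1}

The subject of this paper is the generalized surface quasi-geostrophic (gSQG) equation
\begin{equation}\label{gsqg}
\partial_t\theta+\mathbf u\cdot\nabla\theta=0,\qquad \mathbf u=\nabla^\perp(-\Delta)^{-s}\theta,\qquad x\in\R^2,
\end{equation}
with $0<s\le1$ and $(a_1,a_2)^\perp=(a_2,-a_1)$. We write $(-\Delta)^{-s}\theta=\cG\theta=G*\theta$, where
\[
G(x)=\frac{\Gamma(1-s)}{2^{2s}\pi\Gamma(s)}\,|x|^{2s-2}\quad\text{if }s<1,\qquad G(x)=-\frac1{2\pi}\log|x|\quad\text{if }s=1 .
\]

The value $s=\frac12$ gives the SQG equation \cite{CMT}, and $s=1$ gives the Euler equation. Smooth solutions exist for a short time \cite{CCCGW,CCW}. For $s<1$ there is no counterpart of the global theory of the Euler equation, and global smooth solutions have been found one family at a time. Most of them move rigidly. Rotating solutions were constructed by Castro, C\'ordoba and G\'omez-Serrano \cite{CCG}, and traveling vortex pairs, or dipoles, by Gravejat and Smets \cite{GrS}; see also \cite{Ao,CQZZ,Go}. Cao, Lai and Qin \cite{CLQ} proved the existence, uniqueness and orbital stability of a family of slow dipoles. Their stability theorem concerns odd perturbations and applies as long as a regular solution exists. Global smooth solutions that do not move rigidly were obtained from an unstable radial vortex by Castro, Faraco, Mengual and Solera \cite{CFMS}.

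Results on a single dipole are the first step toward treating dipoles as the solitons of \eqref{gsqg}. The next question is whether they can be superposed. Given several dipoles with different velocities, is there a solution that exists for all large times and approaches their sum, and is it unique? For dispersive equations such questions were answered by Merle \cite{Mer} and Martel \cite{Mar}; see \cite{MRT} for water waves.

The closest earlier work is due to D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP1} and concerns $s=1$. They constructed a solution with continuous vorticity, odd in both variables, that approaches two dipoles with power-law cores moving in opposite directions. In \cite{DDMP2} they treated an expanding spiral of vortices. Also for $s=1$, and under odd symmetry, the orbital stability of sums of dipoles was proved in \cite{AJY,CJY}. General configurations of concentrated vortices have been controlled on finite time intervals, whose length may grow as the cores shrink; see \cite{DDMW,MP,Mey} for the Euler equation and \cite{CGM,Ros} for the gSQG equation. We are not aware of an earlier construction of a multi-dipole solution for any $s<1$.

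There are three difficulties. Dipoles interact through fields that decay only algebraically. Without odd symmetry a dipole is no longer a maximizer in the variational problem that produces it. Most importantly, for $s<1$ stability in $L^2$ says nothing about smoothness, while the usual Sobolev estimates lose a factor $e^{Ct}$.

In this paper we answer both questions for slow dipoles, for all $0<s\le1$ and for any number of dipoles moving in any directions.

\subsection{Main results}

Let $B(x,r)$ be the open disk with center $x$ and radius $r$, and let $B_r=B(0,r)$. A \emph{profile} is a nonzero radial function $\Theta\in C_c^\infty(B_1)$ that is monotone in $|x|$. Its mass is $\kappa=\int\Theta\neq0$. We use the following dipoles. Existence results of this kind are well known \cite{Ao,CLQ,CQZZ}. We include a proof because we need prescribed profiles and smooth dependence on parameters.

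\begin{proposition}\label{propD}
Let $\Theta_1,\Theta_2$ be profiles with $\kappa_1+\kappa_2=0$. There is a number $d_*=d_*(s,\Theta_1,\Theta_2)$ such that, whenever $D=p_1-p_2$ satisfies $|D|\ge d_*$, equation \eqref{gsqg} has a traveling wave
\[
Q_1(x-p_1-tW)+Q_2(x-p_2-tW).
\]
Here $Q_i\in C_c^\infty(B_2)$ is a rearrangement of $\Theta_i$ with $\int xQ_i=0$. Both $Q_i$ and $W$ depend smoothly on $D$, and for every $k$,
\[
\|Q_i-\Theta_i\|_{C^k}=O(|D|^{2s-4}),\qquad W=\kappa_2\nabla^\perp G(D)+O(|D|^{2s-5}).
\]
\end{proposition}

Throughout the paper we fix profiles $\Theta_1,\dots,\Theta_N$ and a partition of $\{1,\dots,N\}$ into at least two \emph{clusters}, subject to the following hypothesis.
\begin{itemize}
\item[$(\mathbf H)$.] Each cluster is either a pair $\{i,i'\}$ with $\kappa_i+\kappa_{i'}=0$, or a singleton. If $s=1$, all clusters are pairs.
\end{itemize}
We put $\beta=4-2s$ if all clusters are pairs, and $\beta=3-2s$ otherwise. In both cases $\beta>1$.

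For each pair choose points $p_i,p_{i'}$ with $|p_i-p_{i'}|\ge d_*(s,\Theta_i,\Theta_{i'})$, and let $Q_i,Q_{i'}$ and $W_i=W_{i'}$ be those constructed in Proposition \ref{propD}. For a singleton choose any $p_i$, and let $Q_i=\Theta_i$ and $W_i=0$. The free superposition of these waves is
\[
Q(x,t)=\sum_{i=1}^NQ_i(x-p_i-tW_i).
\]

We begin with existence.

\begin{theorem}\label{thmE}
Let $0<s\le1$, assume $(\mathbf H)$, and suppose that different clusters have different velocities. Then there are a time $T_0>0$ and a solution $\theta\in C^\infty(\R^2\times[T_0,\infty))$ of \eqref{gsqg} such that, for $t\ge T_0$:
\begin{itemize}
\item[(i)] $\theta(t)$ is supported in the disjoint disks $B(p_i+tW_i,\frac32)$, and its restriction to the $i$-th disk is a rearrangement of $\Theta_i$;
\item[(ii)] $\|\theta(t)-Q(t)\|_{C^k}\le C_k\,t^{1-\beta}$ for every $k$.
\end{itemize}
\end{theorem}

\begin{remark}
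The threshold $d_*$ does not depend on the number of dipoles or on the differences between their velocities. After a shift of time, the theorem gives global solutions with $C_c^\infty$ data whose supports have linearly growing diameter, while all derivatives stay bounded.
\end{remark}

Uniqueness holds in a class of weak solutions modeled on the regular solutions of \cite{CLQ}.

\begin{definition}\label{defR}
Let $\theta$ be bounded, weakly continuous in time, and supported in $N$ disjoint closed disks that move continuously. Its restrictions $\theta_1,\dots,\theta_N$ to these disks are its \emph{cores}. We call $\theta$ a \emph{regular solution} if
\begin{equation}\label{weak}
\frac d{dt}\int\theta h=\int\theta\,\partial_th+\frac12\iint\nabla^\perp G(x-x')\cdot\big(\nabla h(x)-\nabla h(x')\big)\theta(x)\theta(x')\,dx\,dx'
\end{equation}
for all smooth $h(x,t)$, and if the energy $E(\theta)=\frac12\int\theta\,\cG\theta$ and the distribution function of each core are independent of time.
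\end{definition}

Every smooth solution supported in such disks is regular.

\begin{theorem}\label{thmU}
In the setting of Theorem \ref{thmE}, let $\tilde\theta$ be a regular solution, defined for large $t$, whose $i$-th core is supported in $B(p_i+tW_i,\frac32)$. If
\[
\|\tilde\theta(t)-Q(t)\|_{L^1}\to0\quad\text{as }t\to\infty,
\]
then $\tilde\theta(t)=\theta(t)$ for all large $t$. In particular, $\tilde\theta$ is smooth for large $t$.
\end{theorem}

\begin{remark}
Both theorems appear to be new for $s=1$ as well. The power-law dipoles of \cite{CLQ,DDMP1} have finite regularity at the edge of their cores, so they are not among the dipoles used here. We make no claim that $\theta$ is stable under perturbations of its initial data.
\end{remark}

\subsection{Desingularization of scattering point vortices}

The point vortex system associated with \eqref{gsqg} is
\begin{equation}\label{pv}
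\dot Z_i=\sum_{j\ne i}\kappa_j\nabla^\perp G(Z_i-Z_j).
\end{equation}
We say that a solution on $[0,\infty)$ \emph{scatters} if there is $c>0$ such that, for all $t\ge0$, we have $c\le|Z_i-Z_{i'}|\le c^{-1}$ within each pair and $|Z_i-Z_j|\ge c(1+t)$ between different clusters. Apart from excluding collisions, this restricts only the final behavior. The vortices may interact strongly and change partners before they separate.

\begin{theorem}\label{thmP}
Let $0<s\le1$, assume $(\mathbf H)$, and let $Z$ be a solution of \eqref{pv} that scatters. For every small $\ep>0$, equation \eqref{gsqg} has a solution $\theta_\ep\in C^\infty(\R^2\times[0,\infty))$ of the form
\[
\theta_\ep(x,t)=\frac1{\ep^2}\sum_{i=1}^N\Theta_{i,\ep}\Big(\frac{x-Z_i(t)}\ep,t\Big).
\]
Here $\Theta_{i,\ep}(\cdot,t)\in C_c^\infty(B_2)$ is a rearrangement of $\Theta_i$, and
\[
\sup_{t\ge0}\|\Theta_{i,\ep}(\cdot,t)-\Theta_i\|_{C^k}\le C_k\,\ep\qquad\text{for every }k.
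\]
\end{theorem}

An example is the motion of four vortices of alternating sign at the points $(\pm a(t),\pm b(t))$, in which two dipoles meet head-on and exchange partners. The construction in \cite{DDMP1} covers this motion for $s=1$ once the outgoing dipoles are far apart. Theorem \ref{thmP} covers it on any half-line $[-T,\infty)$, and so includes the exchange. It does not cover the whole real line, which is a question raised in \cite{DDMP1}.

We now outline the proofs and the sources of the ideas. In Section \ref{sec2} we solve exactly for a cluster in a steady external field. As in \cite{CS}, the distribution function is prescribed by means of the Nash--Moser theorem. A slow manifold iteration (compare \cite{Mac}) then gives a $2N$-parameter family of states that is invariant up to an error smaller than any negative power of the distance between clusters.

In Section \ref{sec3} we solve \eqref{gsqg} backward from this family, following the compactness scheme of \cite{Mar,Mer,DDMP1}. The $L^2$ error is controlled by a functional of Arnol'd's type \cite{Arn}, which becomes coercive once the center of mass of \emph{each core} is fixed. Higher derivatives are controlled in coordinates where the streamlines are circles. There the angular derivative commutes with the main transport term, and this turns the exponential loss into a polynomial one.

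In Section \ref{sec4} we adjust the coordinates so that the error vanishes along the constructed solution, and deduce uniqueness.

\section{Slow dipoles and approximate solutions}\label{sec2}

We put $\gamma=4-2s\in[2,4)$, so that $\nabla^2G$ is homogeneous of degree $-\gamma$. The $L^2$ product and norm are $(\cdot,\cdot)$ and $\|\cdot\|$. For smooth functions on a closed disk, the symbol $O(\cdot)$ refers to every $C^k$ norm.

Let $\{a,b\}=\nabla^\perp a\cdot\nabla b$. This bracket commutes with area-preserving maps, that is, maps with Jacobian one. The integral $\int a\{b,c\}$ is invariant under cyclic permutations when one factor has compact support. Let $\sR=y_1\partial_2-y_2\partial_1$ be the angular derivative, let $\langle u\rangle$ be the mean of $u$ over circles about the origin, and let $u_{\ne}=u-\langle u\rangle$. For a smooth radial function $P$ we have
\[
\{P,u\}=\Omega_P\,\sR u,\qquad \Omega_P:=-P'(r)/r .
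\]
The derivative of a family of area-preserving embeddings of a disk has the form $\dot\Phi=D\Phi\,\nabla^\perp\chi$. We call $\chi$ its \emph{generator}. It is defined up to a constant and satisfies $\frac d{dt}(u\circ\Phi)=\dot u\circ\Phi+\{\chi,u\circ\Phi\}$.

\subsection{The limiting problem}

When all distances tend to infinity, each core becomes an isolated radial vortex. Let $\Theta$ be a profile with sign $\sigma$, and put
\[
w=\Omega_\Theta,\qquad P^0=\cG\Theta,\qquad \Omega^0=\Omega_{P^0}.
\]
Then $\sigma w\ge0$, and differentiating $P^0=\cG\Theta$ gives
\begin{equation}\label{trans}
\cG(wy)=\Omega^0y .
\end{equation}
In the next three proofs we assume, as we may, that $\sigma=1$. The first lemma is a classical type of statement; see \cite{GaS} for $s=1$.

\begin{lemma}\label{lemLin}
We have $\sigma\Omega^0>0$ on $\R^2$. If $g\in L^2(|w|\,dy)$ and $\langle g\rangle=0$, then
\begin{equation}\label{lin}
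\int w\Omega^0g^2\ge(wg,\cG(wg)),
\end{equation}
with equality only if $g$ agrees $|w|\,dy$-almost everywhere with a linear function.
\end{lemma}

\begin{proof}
For distinct $r,r'>0$, the function $k(\phi)=G(r-r'e^{i\phi})$ is even, and $k'<0$ on $(0,\pi)$. For $m\ne0$ let
\[
G_m(r,r')=\int_{-\pi}^\pi k(\phi)\cos m\phi\,d\phi=-\frac2m\int_0^\pi k'(\phi)\sin m\phi\,d\phi .
\]
Then $G_1>0$. For $|m|\ge2$ we have $|G_m|<G_1$, because $|\sin m\phi|<|m|\sin\phi$ on $(0,\pi)$. With $d\mu=wr\,dr$, identity \eqref{trans} reads
\[
r\Omega^0(r)=\int G_1(r,r')\,r'\,d\mu(r').
\]
Hence $\Omega^0>0$ away from the origin. Differentiating \eqref{trans} at the origin gives $\Omega^0(0)=\int|\nabla G(y)|\,y_1^2|y|^{-1}w\,dy>0$.

Write $g=\sum_{m\ne0}g_m(r)e^{im\phi}$. The difference of the two sides of \eqref{lin} is
\[
\pi\sum_{m\ne0}\iint\Big[G_1\Big(\frac{r'}r|g_m(r)|^2+\frac r{r'}|g_m(r')|^2\Big)-2G_m\operatorname{Re}g_m(r)\overline{g_m(r')}\Big]d\mu\,d\mu .
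\]
Each term is nonnegative. For $|m|\ge2$ it vanishes only if $g_m=0$, and for $|m|=1$ only if $g_m/r$ is constant.
\end{proof}

Next we straighten the level curves of a stream function close to $P^0$. This is a version with parameters of the isochore Morse lemma \cite{CV}. We use Hamilton's notion of a smooth tame map. Products, compositions, integrals over a parameter and inversion of diffeomorphisms are smooth tame operations \cite[Section II.2]{Ham}.

\begin{lemma}\label{lemMorse}
On a neighborhood of $P^0$ in $C^\infty(\bar B_4)$ there is a smooth tame map $\Psi\mapsto\varphi_\Psi\in C^\infty(\bar B_5;\R^2)$ such that $\varphi_{P^0}=\id$, each $\varphi_\Psi$ is an area-preserving embedding, and $P_\Psi:=\Psi\circ\varphi_\Psi$ is radial on $\bar B_{5/2}$. The derivative of $\Psi\mapsto\theta[\Psi]:=\Theta\circ\varphi_\Psi^{-1}$ in the direction $u$ is
\begin{equation}\label{APsi}
A_\Psi u=\Big(\frac w{\Omega_{P_\Psi}}\,(u\circ\varphi_\Psi)_{\ne}\Big)\circ\varphi_\Psi^{-1}.
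\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lemLin}, $P^0=p(|x|^2/2)$ on $\bar B_4$ for a smooth diffeomorphism $p$ of $\R$. Take $\eta\in C_c^\infty(B_4)$ with $\eta=1$ on $B_3$, and set
\[
q=\tfrac12|x|^2+\eta\big(p^{-1}\circ\Psi-\tfrac12|x|^2\big).
\]
This function is uniformly convex, and its minimum point $x_0$ depends smoothly on $\Psi$. By Taylor's formula, $q=q(x_0)+\frac12|m|^2$, where
\[
m(x)=\Big(2\int_0^1(1-t)\,D^2q\big(x_0+t(x-x_0)\big)\,dt\Big)^{1/2}(x-x_0).
\]
The map $m$ is close to the identity on $\bar B_8$. On $\bar B_7\subset\mathbb C$ define $J=\det D(m^{-1})$ and
\[
\alpha(z)=\frac1{2\pi}\int_0^{2\pi}t\Big(\frac J{\langle J\rangle}-1\Big)(e^{it}z)\,dt,\qquad
n(z)=\Big(2\int_0^1t\,\langle J\rangle(tz)\,dt\Big)^{1/2}e^{i\alpha(z)}z .
\]
Then $1+\sR\alpha=J/\langle J\rangle$. The map $n$ sends circles about the origin to such circles, and polar coordinates give $\det Dn=\langle J\rangle(1+\sR\alpha)=J$. Thus $\varphi_\Psi=(n\circ m)^{-1}$ preserves area and makes $q$ radial. Since $\Psi=p\circ q$ on $B_3$, the function $P_\Psi$ is radial on $\bar B_{5/2}$. All the operations used are smooth tame. For the inversions, we first extend the maps to diffeomorphisms by cutting off their difference from the identity.

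Let $\chi$ be the generator of the variation of $\varphi_\Psi$ in the direction $u$. The variation of $P_\Psi$ is $u\circ\varphi_\Psi-\Omega_{P_\Psi}\sR\chi$, and it is radial. Hence $\sR\chi=(u\circ\varphi_\Psi)_{\ne}/\Omega_{P_\Psi}$. The variation of $\theta[\Psi]$ is $(w\sR\chi)\circ\varphi_\Psi^{-1}$, which gives \eqref{APsi}.
\end{proof}

We call $f$ \emph{admissible} if $\Theta+f$ is a rearrangement of $\Theta$ supported in $\bar B_2$. In that case we put $I(f)=\frac\sigma2\int|y|^2f$. The next proof compares $\Theta+f$ with the rearrangement adapted to a perturbed potential, an idea used in \cite{LMR}.

\begin{lemma}\label{lemCo}
If $f$ is admissible and $P$ is smooth and radial, then
\begin{equation}\label{Ibound}
|(P,f)|\le\|\Omega_P\|_{L^\infty(B_2)}I(f),\qquad \|f\|^2\le2\|w\|_\infty I(f).
\end{equation}
There is $c>0$ such that, if in addition $\|f\|\le c$ and $|\int yf|\le c\|f\|$, then
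\begin{equation}\label{co1}
-(P^0,f)-\tfrac12(f,\cG f)\ge c\,I(f).
\end{equation}
\end{lemma}

\begin{proof}
The function $M(r)=-\int_{B_r}f$ is nonnegative, and $M(2)=0$. Integration by parts gives
\[
-(P,f)=\int_0^2\Omega_PM\,r\,dr,\qquad I(f)=\int_0^2M\,r\,dr .
\]
This proves the first bound. It also shows that $-(P^0,f)$ is comparable to $I(f)$.

Write $\Theta=F(-|y|^2/2)$, where $F$ is nondecreasing with Lipschitz constant $\|w\|_\infty$. The Legendre transform $J$ of a primitive of $F$ is strongly convex with modulus $\|w\|_\infty^{-1}$, and $-|y|^2/2$ is a subgradient of $J$ at $\Theta(y)$. Therefore
\[
0=\int_{B_2}\big(J(\Theta+f)-J(\Theta)\big)\ge-I(f)+\frac{\|f\|^2}{2\|w\|_\infty},
\]
which is the second bound.

Suppose that the last assertion fails for $c=1/n$ and $f=f_n$. Let $a_n>0$ be given by $a_n^2=-(P^0,f_n)$, so that $a_n\to0$. By \eqref{Ibound}, a subsequence of $f_n/a_n$ converges weakly in $L^2(B_2)$ to some $f$. We have $\int yf=0$, and $(f,\cG f)\ge2$ by the compactness of $\cG$.

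Fix a smooth $u$ and let $j(a)=(P^0+au,\theta[P^0+au])$. By \eqref{APsi},
\[
j'(a)=(u,\theta[P^0+au]),\qquad j''(0)=\int\frac w{\Omega^0}u_{\ne}^2 .
\]
On $\bar B_2$, the function $\theta[P^0+au]$ is a nondecreasing function of $P^0+au$. The Hardy--Littlewood inequality therefore gives $(P^0+a_nu,\Theta+f_n)\le j(a_n)$. Expanding $j$ and dividing by $a_n^2$, we obtain in the limit $(u,f)\le1+\frac12\int(w/\Omega^0)u_{\ne}^2$. Replacing $u$ by its multiples yields
\[
(u,f)^2\le2\int\frac w{\Omega^0}u_{\ne}^2 .
\]
By the Riesz representation theorem, $f=wg$ with $\langle g\rangle=0$ and $\int w\Omega^0g^2\le2\le(f,\cG f)$. Lemma \ref{lemLin} shows that $g$ is linear. Then $\int yf=0$ forces $f=0$, a contradiction.
\end{proof}

From now on an index $i$ on these objects refers to the profile $\Theta_i$. We write $i\sim j$ if $i$ and $j$ belong to the same cluster. Terms involving the partner $i'$ are omitted for a singleton.

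\begin{corollary}\label{corCo}
For each cluster $\mathfrak c$ there is $\eta_*\in(0,\frac1{20})$, depending only on $s$ and its profiles, with the following property. For $i\in\mathfrak c$, let $P_i$ be radial, let $f_i$ be admissible, and suppose that
\begin{equation}\label{close}
\|\varphi_i-\id\|_{C^1(\bar B_2)}+\|P_i-P_i^0\|_{C^2(\bar B_2)}+\|K_{ii'}\|_{C^0(\bar B_6)}\le2\eta_*,
\end{equation}
$\|f_i\|\le\eta_*$ and $\int\varphi_if_i=0$. Then, with $K_{ii}=G$,
\[
-\sum_{i\in\mathfrak c}(P_i,f_i)-\frac12\sum_{i,j\in\mathfrak c}\iint K_{ij}\big(\varphi_i(y)-\varphi_j(y')\big)f_i(y)f_j(y')\ge\eta_*\sum_{i\in\mathfrak c}I(f_i).
\]
\end{corollary}

\begin{proof}
We have $|\int yf_i|\le C\eta_*\|f_i\|$, so \eqref{co1} applies to each $f_i$. Moreover,
\[
|G(\varphi_i(y)-\varphi_i(y'))-G(y-y')|\le C\eta_*|y-y'|^{2s-2}.
\]
By Young's inequality and \eqref{Ibound}, the left side of the claim differs from the sum of the left sides of \eqref{co1} by at most $C\eta_*\sum I(f_i)$.
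\end{proof}

\subsection{A cluster in a steady external field}

We use the Nash--Moser theorem in the following form \cite[Theorems II.3.1.1 and III.1.1.1]{Ham}. A smooth tame map between tame Fr\'echet spaces has a smooth local inverse at a point if, on a neighborhood of that point, its derivative is invertible and the family of inverses is continuous and tame.

\begin{lemma}\label{lemNM}
Fix a cluster $\mathfrak c$. For $K_{ii'}\in C^\infty(\bar B_6)$ and $e_i\in C^\infty(\bar B_4)$ near zero, the system
\begin{equation}\label{frozen}
\Psi_i=\cG\omega_i+K_{ii'}*\omega_{i'}-v_i\cdot x-e_i\ \text{ on }\bar B_4,\qquad
\omega_i=\theta_i[\Psi_i],\qquad\int x\,\omega_i=0\qquad(i\in\mathfrak c)
\end{equation}
has a solution $(\Psi_i,v_i)\in C^\infty(\bar B_4)\times\R^2$ that depends smoothly on $(K,e)$ and equals $(P_i^0,0)$ at the origin.
\end{lemma}

\begin{proof}
Regard the first equation as the definition of $e$, and consider the smooth tame map $(\Psi,v,K)\mapsto(e,\int x\omega,K)$. Inverting its derivative amounts to inverting
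\[
\mathcal L(u,v)=\Big(u_i-\cG A_{\Psi_i}u_i-K_{ii'}*A_{\Psi_{i'}}u_{i'}+v_i\cdot x,\ \int x\,A_{\Psi_i}u_i\Big)_{i\in\mathfrak c}.
\]
On $(L^2(B_4)\times\R^2)^{\mathfrak c}$ this operator is a compact perturbation of the identity.

At $\Psi=P^0$, $K=0$ the equations decouple. If $(u,v)$ is in the kernel, then $\langle u\rangle=0$, and $g=u/\Omega^0$ satisfies
\[
\Omega^0g-\cG(wg)=-v\cdot y,\qquad\int ywg=0 .
\]
Multiplying by $w\,v\cdot y$, integrating and using \eqref{trans}, we get $v=0$. Lemma \ref{lemLin} then gives $wg=0$, so $u=\cG(wg)=0$. Hence $\mathcal L$ is invertible at this point.

The operators $A_\Psi$ are self-adjoint and uniformly bounded on $L^2(B_4)$, and they are strongly continuous in $\Psi$. Since $\cG$ is compact, $\cG A_\Psi=(A_\Psi\cG)^*$ is continuous in norm. The same holds for the other terms. Thus $\mathcal L^{-1}$ exists, and is bounded and continuous, for $(\Psi,K)$ near $(P^0,0)$.

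Since $\cG$ gains $2s$ derivatives, smooth data give smooth solutions. The chain rule and interpolation yield, for a fixed $l$,
\[
\|A_\Psi u\|_{H^k}\le C_k\big(\|u\|_{H^k}+(1+\|\Psi\|_{C^{k+l}})\|u\|\big).
\]
For $h$ supported in $\bar B_2$ and any $\delta>0$ we have
\[
\|\cG h\|_{H^k(B_4)}\le\delta\|h\|_{H^k}+C_{k,\delta}\|h\|,\qquad \|K*h\|_{H^k(B_4)}\le C_k\|K\|_{C^k}\|h\| .
\]
Taking $\delta$ small, we find that $\mathcal L(u,v)=z$ implies
\[
\|u\|_{H^k}+|v|\le C_k\big(\|z\|_{H^k}+(1+\|\Psi\|_{C^{k+l}}+\|K\|_{C^k})\|z\|\big).
\]
So the family of inverses is tame. By interpolation it is continuous in $C^\infty$, and the Nash--Moser theorem applies.
\end{proof}

For each cluster, fix closed convex neighborhoods $\mathcal U$ and $\mathcal V$ of zero with the following properties. Lemma \ref{lemNM} applies for $(K,e)\in\mathcal U\times\mathcal V$, and there the left side of \eqref{close} is at most $\eta_*$ for $\varphi_i=\varphi_{\Psi_i}$ and $P_i=P_{\Psi_i}$. We also require $\bar B_4\subset\varphi_i(B_5)$.

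Given points $X_1,\dots,X_N$, we write $X_{ij}=X_i-X_j$. From now on we take
\begin{equation}\label{Kij}
K_{ij}(z)=G(X_{ij}+z)-G(X_{ij})-z\cdot\nabla G(X_{ij}),\qquad z\in\bar B_6,\quad i\ne j.
\end{equation}
Then $\partial_X^\alpha K_{ij}=O(|X_{ij}|^{-\gamma-|\alpha|})$. For a pair $\mathfrak c$, choose $d_{\mathfrak c}\ge100$ such that $(K_{ii'},K_{i'i})\in\mathcal U$ whenever $|X_{ii'}|>d_{\mathfrak c}$. Put $d_*=d_{\mathfrak c}+3$.

\medskip
\noindent{\bf Proof of Proposition \ref{propD}:}
Let $X_i=p_i$ and $|D|>d_{\mathfrak c}$. Let $Q_i=\omega_i$ be given by \eqref{frozen} with $e=0$. In coordinates centered at $p_i$, the stream function of $\sum_jQ_j(\cdot-p_j)$ differs from $\Psi_i$ by an affine function. The velocity near this core is therefore $\nabla^\perp\Psi_i+W_i$, with $W_i$ constant. Since $\{\Psi_i,Q_i\}=0$, we have $\int Q_i\nabla^\perp\Psi_i=0$. Integrating the velocity against $Q_i$ gives
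\[
\kappa_iW_i=\iint\nabla^\perp G(X_{ii'}+x-x')\,Q_i(x)Q_{i'}(x')\,dx\,dx' .
\]
As $\nabla G$ is odd and $\kappa_1=-\kappa_2$, we get $W_1=W_2=:W$. So we have a traveling wave.

By \eqref{Kij}, $Q_i-\Theta_i=O(|D|^{-\gamma})$ and $\nabla_DQ_i=O(|D|^{-\gamma-1})$. Since $\int xQ_i=0$, Taylor expansion gives
\begin{equation}\label{Wexp}
\nabla_D^l\big(W(D)-W^0(D)\big)=O(|D|^{-\gamma-1-l})\quad(l=0,1),\qquad W^0(D):=\kappa_2\nabla^\perp G(D).
\end{equation}
This proves the proposition.\qed

\subsection{An almost invariant manifold}

Define
\[
\rho(X)=\Big(\sum_{i\not\sim j}|X_{ij}|^{-2}\Big)^{1/2},\qquad
\cD=\Big\{X\in\R^{2N}:\ \rho<\tfrac1{100},\ |X_{ii'}|>d_{\mathfrak c}\text{ for each pair }\mathfrak c\Big\}.
\]
Let $\mathsf T$ denote the collection of the derivatives $\sum_{i\in\mathfrak c}\nabla_{X_i}$, each of which translates one cluster rigidly. Consider smooth functions $a$ on $\cD$ with values in a Euclidean space or in a space of smooth functions on a closed disk. We write $a\in S^m$ if
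\[
\partial_X^\alpha\mathsf T^\mu a=O(\rho^{m+|\mu|})\qquad\text{for all }\alpha,\mu,
\]
and we put $S^\infty=\bigcap_mS^m$. Thus $K_{ii'}\in S^0$, and $K_{ij}\in S^\gamma$ for $i\not\sim j$.

Bounded subsets of $C^\infty$ are relatively compact, so the chain rule gives the following \emph{composition rule}. Let $F$ be a smooth map between such spaces, and let $a,a'\in S^0$ take values in a closed convex subset of its domain. Then $F(a)\in S^0$, and $a-a'\in S^m$ implies $F(a)-F(a')\in S^m$. If $F$ also depends linearly on a further argument, the order of that argument is added.

Let $e=(e_i(X))\in S^\gamma$ take values in the sets $\mathcal V$. Lemma \ref{lemNM}, applied to each cluster, defines $\Psi_i,\varphi_i,P_i,\omega_i\in S^0$. Define a vector field $V$ on $\cD$ by
\begin{equation}\label{V}
V_i=\sum_{j\ne i}V_{ij},\qquad V_{ij}=\frac1{\kappa_i}\iint\nabla^\perp G(X_{ij}+x-x')\,\omega_i(x)\omega_j(x')\,dx\,dx' .
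\end{equation}
As in the last proof,
\begin{equation}\label{mom}
V_{ii'}=V_{i'i}.
\end{equation}
For $\zeta\in\R^{2N}$ we write $\partial_\zeta=\zeta\cdot\nabla_X$ and $|\zeta|_{\inn}=\sum_{\text{pairs}}|\zeta_i-\zeta_{i'}|$.

\begin{lemma}\label{lemV}
We have $V\in S^0$, $V_i-V_{i'}\in S^1$ and $|X_{ii'}|^{-1}(V_i-V_{i'})\in S^\gamma$. Moreover, $\partial_V$ maps $S^m$ into $S^{m+1}$, and $\partial_VK_{ij}\in S^\gamma$ for all $i\ne j$.
\end{lemma}

\begin{proof}
Clearly $V_{ii'}\in S^0$, and $V_{ij}\in S^{\gamma-1}\subset S^1$ for $i\not\sim j$. By \eqref{mom},
\[
V_i-V_{i'}=\sum_{j\not\sim i}(V_{ij}-V_{i'j})\in S^{\gamma-1}.
\]
This gives the first two claims. It also gives the bounds in the third claim at points where $\rho|X_{ii'}|\ge\frac14$.

Where $\rho|X_{ii'}|<\frac14$, we write $V_{ij}-V_{i'j}$ as the integral of
\[
\int_0^1\nabla\nabla^\perp G\big(X_{i'j}+x'-x''+t(X_{ii'}+x-x')\big)\,dt\;(X_{ii'}+x-x')
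\]
against $\omega_i(x)\omega_{i'}(x')\omega_j(x'')/(\kappa_i\kappa_{i'})$. The argument of $G$ has length at least $1/(2\rho)$, so the bounds hold there too.

Finally, $\partial_V$ is a combination of the derivatives $\mathsf T$ with coefficients in $S^0$, and of coordinate derivatives with coefficients $V_i-V_{i'}\in S^1$. Hence it raises the order by one. For partners we have $\partial_VK_{ii'}=(V_i-V_{i'})\cdot\nabla_{X_i}K_{ii'}$. This lies in $S^\gamma$ by the third claim, since $|X_{ii'}|\nabla_{X_i}K_{ii'}\in S^0$.
\end{proof}

Put $\Phi_i=X_i+\varphi_i$. For $f=(f_1,\dots,f_N)$ define
\begin{equation}\label{Kop}
(\cK f)_i(y)=\sum_j\int G\big(\Phi_i(y)-\Phi_j(y')\big)f_j(y')\,dy' .
\end{equation}
Let $\chi_i^V$ be the generator of $\partial_V\Phi_i$. We define the \emph{residual} on $\bar B_2$ by
\begin{equation}\label{res}
r=\cK\Theta-\chi^V-P .
\end{equation}
If $\nabla r$ vanished, then $\sum_i\Theta_i\circ\Phi_i^{-1}$ would solve \eqref{gsqg} along each trajectory of $V$.

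\begin{proposition}\label{propSM}
The function $e\in S^\gamma$ can be chosen so that $\nabla r\in S^\infty$.
\end{proposition}

\begin{proof}
Define $h_i$ on $\bar B_4$ by $\partial_V\varphi_i=(\nabla^\perp h_i)\circ\varphi_i$ and $h_i(0)=0$. Set
\[
(\cT e)_i=h_i-\sum_{j\not\sim i}K_{ij}*\omega_j .
\]

\emph{Step 1. It suffices to have $e-\cT e\in S^\infty$.} Let $\psi_i=(\cK\Theta)_i\circ\varphi_i^{-1}$. By \eqref{frozen} and \eqref{Kij}, the function
\[
\tilde r_i:=r_i\circ\varphi_i^{-1}=\psi_i-V_i\cdot x^\perp-h_i-\Psi_i
\]
differs from $(e-\cT e)_i$ by an affine function. We also have
\[
\int\omega_i\nabla^\perp\psi_i=\kappa_iV_i,\qquad\int\omega_i\nabla^\perp h_i=\partial_V\int x\,\omega_i=0,\qquad\int\omega_i\nabla^\perp\Psi_i=0 .
\]
Hence $\int\omega_i\nabla\tilde r_i=0$. This determines the affine part:
\[
\nabla\tilde r_i=\nabla(e-\cT e)_i-\kappa_i^{-1}\int\omega_i\nabla(e-\cT e)_i .
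\]

\emph{Step 2. The map $\cT$ gains one order.} The function $h$ depends smoothly on $(K,e)$ and linearly on $\partial_V(K,e)$. By Lemma \ref{lemV}, $\cT e\in S^\gamma$.

Suppose that $e-e'\in S^m$. Then $\omega-\omega'$ and $V-V'$ lie in $S^m$. By \eqref{mom}, $(V-V')_i-(V-V')_{i'}\in S^{m+1}$. Hence $\partial_{V-V'}$ maps $S^0$ into $S^{m+1}$, and
\[
\partial_V(K,e)-\partial_{V'}(K,e')=\partial_V(0,e-e')+\partial_{V-V'}(K,e')\in S^{m+1}.
\]
By the composition rule,
\begin{equation}\label{gain}
e-e'\in S^m\quad\Longrightarrow\quad\cT e-\cT e'\in S^{m+1}.
\end{equation}

\emph{Step 3. Iteration.} Let $\eta\in C_c^\infty(\R)$ equal $1$ near zero. Put $e^0=0$ and
\[
a^n=\cT e^n-e^n,\qquad e^{n+1}=e^n+\eta(\rho/\rho_n)\,a^n .
\]
Suppose that $a^n\in S^{\gamma+n}$, as is true for $n=0$. The cutoffs are bounded in $S^0$ uniformly in $\rho_n$, so $\eta(\rho/\rho_n)a^n\to0$ in $S^{\gamma+n-1}$ as $\rho_n\to0$. Choose $\rho_n$ so that this term takes values in $2^{-n-1}\mathcal V$ and its first $n$ seminorms in $S^{\gamma+n-1}$ are at most $2^{-n}$. Since $(1-\eta(\rho/\rho_n))a^n\in S^\infty$, \eqref{gain} gives
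\[
a^{n+1}=\cT e^{n+1}-\cT e^n+(1-\eta(\rho/\rho_n))a^n\in S^{\gamma+n+1}.
\]
The limit $e$ of the $e^n$ takes values in $\mathcal V$, and $e-e^n\in S^{\gamma+n}$. By \eqref{gain}, $\cT e-e\in S^{\gamma+n}$ for every $n$.
\end{proof}

We fix this $e$ for the rest of the paper. Since $e\in S^\gamma$, Lemma \ref{lemV} and the chain rule give
\begin{equation}\label{shape}
\partial_V(K,\varphi,P,\omega)=O(\rho^\gamma),\qquad\partial_\zeta(K,\varphi,P,\omega)=O\big(\rho^\gamma|\zeta|+|\zeta|_{\inn}\big).
\end{equation}

\subsection{The reduced system}

To treat Theorems \ref{thmE} and \ref{thmP} together, fix $A\ge1$. For $0<\ep\le1$ and $t\ge0$ put
\begin{gather*}
\tau=1+\ep^\gamma t,\qquad\lambda=\tau/\ep,\qquad|\zeta|_t=|\zeta|+\tau|\zeta|_{\inn},\\
\cD_t=\big\{X\in\cD:\ \rho\le A/\lambda,\ \ A^{-1}\le\ep|X_{ii'}|\le A\text{ for each pair}\big\}.
\end{gather*}
Constants may depend on $A$, but not on $\ep$ or $t$.

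\begin{lemma}\label{lemODE}
{\rm(i)} Let $X,Y$ be $C^1$ curves on $[t_1,T)$, $T\le\infty$. Suppose that the segment from $X(t)$ to $Y(t)$ lies in $\cD_t$, and that $X-Y\to0$ as $t\to T$. With $F=\dot X-V(X)-\dot Y+V(Y)$, we have
\[
|X(t)-Y(t)|\le C\int_t^T|F(t')|_{t'}\,dt'.
\]
{\rm(ii)} Let $Y$ be a $C^1$ curve on $[T_0,\infty)$ such that the unit ball about $Y(t)$ lies in $\cD_t$. If $\int_{T_0}^\infty|\dot Y-V(Y)|_t\,dt$ is small enough, then $\dot X=V(X)$ has a solution $X^*$ on $[T_0,\infty)$ with
\[
|X^*(t)-Y(t)|\le C\int_t^\infty|\dot Y-V(Y)|_{t'}\,dt'.
\]
\end{lemma}

\begin{proof}
The masses of the $\omega_i$ are constant, so \eqref{V} gives
\[
|\partial_\zeta V_{ij}|\le C|X_{ij}|^{-\gamma}\big(|\zeta_i-\zeta_j|+\|\partial_\zeta\omega\|\big).
\]
Lemma \ref{lemV} gives $|\mathsf T(V_i-V_{i'})|\le C|X_{ii'}|\rho^{\gamma+1}$. We combine these bounds with \eqref{mom} and \eqref{shape}, and use $\gamma\ge2$. For $\delta=X-Y$ this yields
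\[
|\dot\delta|\le C\ep^\gamma\big(\tau^{-2}|\delta|+|\delta|_{\inn}\big)+|F|,\qquad
|\dot\delta|_{\inn}\le C\ep^\gamma\big(\tau^{-3}|\delta|+\tau^{-2}|\delta|_{\inn}\big)+|F|_{\inn}.
\]
Note that $\int_0^\infty\ep^\gamma\tau^{-2}dt=1$. By Gronwall's lemma, the second inequality gives
\[
|\delta(t)|_{\inn}\le C\int_t^T\big(\ep^\gamma\tau^{-3}|\delta|+|F|_{\inn}\big)\,dt'.
\]
Insert this into the first inequality and integrate. Since $\ep^\gamma(t'-t)\le\tau(t')$, Fubini's theorem gives
\[
|\delta(t)|\le C\int_t^T\big(\ep^\gamma\tau^{-2}|\delta|+|F|_{t'}\big)\,dt'.
\]
Another application of Gronwall's lemma proves (i).

For (ii), solve $\dot X=V(X)$ backward from $X(T)=Y(T)$. By (i) and continuity, the solution stays within distance $\frac12$ of $Y$ on $[T_0,T]$ and obeys the stated bound. Now let $T\to\infty$ along a subsequence.
\end{proof}

\begin{lemma}\label{lemExp}
Let $U_i(X)=\sum_{j\not\sim i}\kappa_j\nabla^\perp G(X_{ij})$. Let $W_i(X_{ii'})$ be the velocity of the isolated dipole, or $0$ for a singleton. In $\cD_t$ we have
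\[
|V-W-U|_t\le C\ep^{\gamma+1}\tau^{-\gamma},\qquad|U|_t\le C\ep^{\gamma-1}\tau^{-\beta},\qquad|\partial_\zeta U|_t\le C\ep^\gamma\tau^{-\beta}|\zeta| .
\]
\end{lemma}

\begin{proof}
Since $\int x\omega_i=0$, we have $V_{ij}=\kappa_j\nabla^\perp G(X_{ij})+O(\rho^{\gamma+1})$ for $i\not\sim j$. Since $e=O(\rho^\gamma)$, we have $V_{ii'}-W_i=O(|X_{ii'}|^{-\gamma}\rho^\gamma)$. This last difference is the same for $i$ and $i'$. The first bound follows.

The other two bounds are immediate for bounded $\tau$. For large $\tau$, consider the field $\sum_{j\in\mathfrak c}\kappa_j\nabla^\perp G(\cdot-X_j)$ of a cluster $\mathfrak c\not\ni i$ on the disk $\bar B(X_i,A/\ep)$. Its derivatives of order $l$ are $O(\lambda^{1-\gamma-l})$ for a singleton, and $O(\ep^{-1}\lambda^{-\gamma-l})$ for a pair. After one differentiation in some $X_j$, $j\in\mathfrak c$, they are $O(\lambda^{-\gamma-l})$. The mean value theorem on the segment from $X_i$ to $X_{i'}$ completes the proof.
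\end{proof}

\section{Proofs of Theorem \ref{thmE} and Theorem \ref{thmP}}\label{sec3}

\subsection{The modulated energy}

We call the family $\varphi(X)$ of Section \ref{sec2} the \emph{standard frame}. For use in Section \ref{sec4} we allow small changes to it. A \emph{frame} is a family $\varphi_i(t,X)$ of area-preserving embeddings of $\bar B_2$, of class $C^1$ in $(t,X)$ with values in $C^\infty$, such that:
\begin{itemize}
\item $\int\varphi_i\Theta_i=0$;
\item its difference from the standard frame, and the first derivatives of this difference in $(t,X)$, are $O(\rho^\gamma)$.
\end{itemize}
For a frame we put $\Phi_i=X_i+\varphi_i$ and $\omega_i=\Theta_i\circ\varphi_i^{-1}$. We define $V$, $\cK$ and $r$ by \eqref{V}, \eqref{Kop} and \eqref{res}, where $\chi^V$ is now the generator of $(\partial_t+\partial_V)\Phi$. The radial functions $P_i(X)$ are always those of the standard frame.

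Let $\theta$ be a regular solution whose cores $\theta_i$ are rearrangements of the $\Theta_i$. Put
\[
X_i(t)=\kappa_i^{-1}\int x\,\theta_i,\qquad f_i=\theta_i\circ\Phi_i-\Theta_i,\qquad\xi=\dot X-V,
\]
where the frame is evaluated at $(t,X(t))$. We assume that $\theta_i$ is supported in $\Phi_i(\bar B_{7/4})$. Then $f_i$ is admissible, $\|f\|\le C$, and
\begin{equation}\label{orth}
\int f_i=0,\qquad\int\varphi_if_i=0 .
\end{equation}
Let $\chi$ be the generator of $\frac d{dt}\Phi(t,X(t))$, and let $b=\cK\Theta-\chi-P$. If $\theta$ is smooth, then \eqref{gsqg} becomes
\begin{equation}\label{feq}
\partial_tf+\{P+\cK f+b,\ \Theta+f\}=0 .
\end{equation}
The modulated energy is
\[
\cF=-(P,f)-\tfrac12(f,\cK f).
\]

\begin{lemma}\label{lemF}
As long as $\rho(X)$ and $\|f\|$ are small enough, the following hold.
\begin{itemize}
\item[(i)] $|\xi|\le C\|f\|$ and $|\xi|_{\inn}\le C\rho^\gamma\|f\|$. Up to a constant, $b_i=r_i-\xi_i\cdot\varphi_i^\perp+O(\rho^\gamma\|f\|)$.
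\item[(ii)] $c\|f\|^2\le c'\sum_iI(f_i)\le\cF\le C\|f\|$.
\item[(iii)] $|\dot\cF|\le C\rho^\gamma\cF+C\|\nabla r\|_{C^1(\bar B_{7/4})}\cF^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) In \eqref{weak}, take $h$ equal to a coordinate function near one core and to zero near the others. This shows that $X$ is $C^1$, and that $\dot X_i$ is given by \eqref{V} with each $\omega_j$ replaced by $\theta_j(X_j+\cdot)$. The masses are unchanged, so the replacement changes $V_{ij}$ by $O(|X_{ij}|^{-\gamma}\|f\|)$. It also preserves \eqref{mom}. This proves the bounds on $\xi$.

The difference $r-b$ is the generator of $\partial_\xi\Phi$. We have $\partial_\xi\Phi_i=\xi_i+\partial_\xi\varphi_i$, and $\partial_\xi\varphi=O(\rho^\gamma\|f\|)$ by \eqref{shape}. This gives the formula for $b$. The field $V$ differs from that of the standard frame by $O(\rho^\gamma)$, so \eqref{shape} also gives
\begin{equation}\label{slow}
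\frac d{dt}(K,\varphi,P)=O(\rho^\gamma).
\end{equation}

(ii) For $i\ne j$, the kernel of $\cK$ differs from $K_{ij}(\varphi_i(y)-\varphi_j(y'))$ by a function of $y$ plus a function of $y'$. By \eqref{orth}, this difference contributes neither to $(f,\cK f)$ nor to $(f,\dot\cK f)$. The terms with $i\not\sim j$ are thus $O(\rho^\gamma)\|f\|^2$. Now apply Corollary \ref{corCo} and \eqref{Ibound}.

(iii) We claim that
\begin{equation}\label{dF}
\dot\cF=-(\dot P,f)-\tfrac12(f,\dot\cK f)+\big(f,\{P,b\}+\cK\{b,\Theta\}\big)+\mathcal B(b).
\end{equation}
Here $\mathcal B(b)=(f,\{\cK f,b\})$ is understood in the symmetrized form
\[
\mathcal B(b)=\frac12\iint\nabla^\perp G(x-x')\cdot\big(\nabla\tilde b(x)-\nabla\tilde b(x')\big)\tilde f(x)\tilde f(x')\,dx\,dx',
\]
and a tilde denotes composition with $\Phi_i^{-1}$ near the $i$-th core.

For smooth $\theta$, equation \eqref{feq} gives $-(P+\cK f,\partial_tf)=(P+\cK f,\{b,\Theta+f\})$. Then \eqref{dF} follows by cyclic permutation, because $\{P,\Theta\}=0$. For a regular solution, let $\bar\theta=\sum\Theta_i\circ\Phi_i^{-1}$ and observe that
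\[
\cF=E(\bar\theta)-E(\theta)+(\cG\bar\theta-\tilde P,\ \theta-\bar\theta).
\]
By conservation of energy and \eqref{weak}, $\dot\cF$ is a quadratic expression in $\theta(t)$ with coefficients determined by $\Phi,\dot\Phi,P,\dot P$. This expression is continuous in $L^2$, and so is the right side of \eqref{dF}. With the coefficients held fixed, the previous computation shows that the two agree on smooth functions. Hence \eqref{dF} holds in general.

By \eqref{Ibound} and \eqref{slow}, $|(\dot P,f)|\le C\rho^\gamma\sum I(f_i)$. The diagonal kernels of $\dot\cK$ are
\[
\nabla G\big(\varphi_i(y)-\varphi_i(y')\big)\cdot\big(\dot\varphi_i(y)-\dot\varphi_i(y')\big),
\]
and they are bounded by $C\rho^\gamma|y-y'|^{2s-2}$. Together with \eqref{slow} and the observation in (ii), this gives $|(f,\dot\cK f)|\le C\rho^\gamma\|f\|^2$.

The last two terms of \eqref{dF} are linear in $b$ and bounded by $C\|\nabla b\|_{C^1(\bar B_{7/4})}\|f\|$. In view of (i), it remains to estimate them for the translations $b_i=\xi_i\cdot\varphi_i^\perp$. For these, $\nabla\tilde b$ is constant on each core. Using \eqref{orth}, we get
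\[
|\mathcal B(b)|\le C\sum_{i\ne j}|\xi_i-\xi_j|\,|X_{ij}|^{-\gamma}\|f\|^2\le C\rho^\gamma\|f\|^2 .
\]
In the standard frame, \eqref{frozen} shows that $(\{P,b\}+\cK\{b,\Theta\})_i\circ\varphi_i^{-1}$ equals, up to constants,
\begin{multline*}
-\xi_i\cdot\nabla\Psi_i+\xi_i\cdot\nabla\cG\omega_i+\sum_{j\ne i}\xi_j\cdot\nabla K_{ij}*\omega_j\\
=(\xi_{i'}-\xi_i)\cdot\nabla K_{ii'}*\omega_{i'}+\xi_i\cdot\nabla e_i+\sum_{j\not\sim i}\xi_j\cdot\nabla K_{ij}*\omega_j .
\end{multline*}
This is $O(|\xi|_{\inn}+\rho^\gamma|\xi|)=O(\rho^\gamma\|f\|)$. A general frame adds a term whose $L^2$ norm is at most $C\rho^\gamma|\xi|$. Constants are orthogonal to $f_i$, so (iii) follows from (ii).
\end{proof}

\subsection{Estimates of higher derivatives}

For even $k$ we use the norm $\|f\|_{H^k}=\|(1-\Delta)^{k/2}f\|$.

\begin{lemma}\label{lemH}
In Lemma \ref{lemF}, let $\theta$ be smooth and let the frame be the standard one. Let $k\ge4$ be even, assume $\|f\|_{H^k}\le1$, and put
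\[
\mathcal N_k=\|f\|_{H^k}\big(\|f\|_{H^{k-s}}+\|f\|_{H^k}^2+\|\nabla r\|_{C^k}\big).
\]
Then
\[
\Big|\frac d{dt}\|\sR^kf\|^2\Big|\le C_k\mathcal N_k,\qquad
\Big|\frac d{dt}\|f\|_{H^k}^2\Big|\le C_k\|\sR^kf\|^{\frac1k}\|f\|_{H^k}^{2-\frac1k}+C_k\mathcal N_k .
\]
\end{lemma}

\begin{proof}
Equation \eqref{feq} reads
\[
\partial_tf+\Omega_P\sR f-w\sR\cK f+\{\cK f,f\}=w\sR b-\{b,f\}.
\]
Let $L$ be $\sR^k$ or $(1-\Delta)^{k/2}$. Both commute with $\sR$. We apply $L$ and take the product with $Lf$. By Lemma \ref{lemF}(i), $\|\nabla b\|_{C^k}\le\|\nabla r\|_{C^k}+C\|f\|$. So the right side contributes at most $C\mathcal N_k$.

All terms are supported in $\bar B_{7/4}$, and we may insert cutoffs on both sides of $\cK$. By \eqref{orth}, its off-diagonal kernels can be replaced by $K_{ij}(\varphi_i(y)-\varphi_j(y'))$, which are uniformly smooth. The diagonal part is $\cG$ conjugated by the maps $\varphi_i$, and these range over a relatively compact set of embeddings near the identity. Thus $\cK$ is a self-adjoint pseudodifferential operator of order $-2s$, diagonal modulo smoothing operators, with uniform bounds.

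\emph{The transport term.} It contributes nothing when $L=\sR^k$. In the other case it contributes
\[
|([L,\Omega_P]\sR f,Lf)|\le C\|\sR f\|_{H^{k-1}}\|f\|_{H^k}.
\]
H\"older's inequality in the joint spectral resolution of $\sR$ and $\Delta$ gives
\[
\|\sR f\|_{H^{k-1}}\le\|\sR^kf\|^{\frac1k}\|f\|_{H^k}^{1-\frac1k}.
\]

\emph{The linear nonlocal term.} The operator $B=w\sR\cK$ has order $1-2s$. The commutator $[L,B]$ has order $k-2s$, and $B+B^*=[w\sR,\cK]$ has order $-2s$. Hence $|(LBf,Lf)|\le C\|f\|_{H^{k-s}}\|f\|_{H^k}$.

\emph{The nonlinear term.} Put $a=\cK f$. By Leibniz's rule,
\[
L\{a,f\}=\{a,Lf\}+\{\cK Lf,f\}+\{[L,\cK]f,f\}+\mathcal R .
\]
Here $\mathcal R$ is a sum of products $\partial^\alpha a\,\partial^\mu f$ with smooth coefficients, where $|\alpha|,|\mu|\le k$ and $|\alpha|+|\mu|\le k+2$. Since $k\ge4$, Sobolev's inequalities give $\|\mathcal R\|\le C\|f\|_{H^k}^2$. The third term obeys the same bound, because $[L,\cK]$ has order less than $k-1$. The first term is orthogonal to $Lf$.

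For the second term we symmetrize the kernel, as in the definition of $\mathcal B$. This is the cancellation used in \cite{CCCGW}, and it gives
\[
|(\{\cK Lf,f\},Lf)|\le C\|f\|_{C^2}\|Lf\|^2\le C\|f\|_{H^k}^3 .\qedhere
\]
\end{proof}

\subsection{Construction of global solutions}

We recall the local theory \cite{CCCGW,CCW,CMT}. Data in $C_c^\infty$ give a unique smooth compactly supported solution, locally in both directions of time. For $k\ge4$ it obeys the standard energy estimate
\begin{equation}\label{local}
\Big|\frac d{dt}\|\theta\|_{H^k}\Big|\le C\|\theta\|_{H^4}\|\theta\|_{H^k},
\end{equation}
where $C$ depends on $k$, $s$ and the area of the support. In particular, the solution continues as long as its $H^4$ norm is bounded.

\begin{proposition}\label{propG}
Given $A$, there is $\lambda_0$ with the following property. Let $0<\ep\le1$, $T_0\ge0$ and $\lambda(T_0)\ge\lambda_0$. Let $X^*$ solve $\dot X=V(X)$ on $[T_0,\infty)$, and suppose that the ball of radius $\frac12$ about $X^*(t)$ lies in $\cD_t$. Then \eqref{gsqg} has a smooth solution on $[T_0,\infty)$ whose cores are rearrangements of the $\Theta_i$, and which satisfies, in the standard frame,
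\begin{equation}\label{conc}
\spt\theta_i\subset\Phi_i(\bar B_{5/4}),\qquad|X-X^*|+\|f\|_{H^k}\le C_{k,n}\lambda^{-n}\quad\text{for all }k,n.
\end{equation}
\end{proposition}

\begin{proof}
Put $\nu=\lambda^{-8}$. Since $\lambda^4\ge\lambda^\gamma\ge1+t$, we have
\begin{equation}\label{ints}
\int_0^\infty\nu\,dt\le1,\qquad\int_t^\infty\lambda^{-n-8}dt'\le\lambda(t)^{-n}.
\end{equation}
Direct integration gives $\int_0^\infty\lambda^{-\gamma}dt\le1$.

For $T>T_0$, solve \eqref{gsqg} backward from $\theta(T)=\sum\Theta_i\circ\Phi_i^{-1}$, with $\Phi$ evaluated at $X^*(T)$. Then $f(T)=0$ and $X(T)=X^*(T)$. Consider an interval $[t_1,T]\subset[T_0,T]$ on which the solution exists and
\begin{equation}\label{boot}
|X-X^*|\le\tfrac14,\qquad\|f\|_{H^4}\le\nu^9,\qquad\spt\theta_i\subset\Phi_i(\bar B_{5/4}).
\end{equation}
No constant below depends on $t_1$ or $T$.

\emph{Step 1. The $L^2$ norm and the centers.} By Proposition \ref{propSM}, $\nabla r=O(\lambda^{-n})$ for every $n$. Lemma \ref{lemF}, Gronwall's lemma and \eqref{ints} give
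\begin{equation}\label{L2}
|\xi|+\|f\|\le C\cF^{1/2}\le C_n\lambda^{-n}\qquad\text{for every }n.
\end{equation}
Lemma \ref{lemODE}(i), with $F=\xi$, then gives $|X-X^*|\le C_n\lambda^{-n}$.

\emph{Step 2. Higher norms.} Let $k\ge4$ be even, and suppose that $\|f\|_{H^k}\le\nu^{2k+1}$ on a subinterval ending at $T$. Define
\[
\mathcal E=\nu^{-2k}\|\sR^kf\|^2+\|f\|_{H^k}^2 .
\]
The weight $\nu^{-2k}$ increases with $t$, and $\|\sR^kf\|^{1/k}\|f\|_{H^k}^{2-1/k}\le\nu\mathcal E$. Thus Lemma \ref{lemH} gives
\[
-\dot{\mathcal E}\le C\nu\mathcal E+C\nu^{-2k}\mathcal N_k .
\]
By assumption, the cubic part of the last term is at most $C\nu\mathcal E$. For the rest we use $\|f\|_{H^{k-s}}\le\|f\|_{H^k}^{1-s/k}\|f\|^{s/k}$ and Young's inequality. For some $M=M(k,s)$ we obtain
\[
-\dot{\mathcal E}\le C\nu\mathcal E+C\nu^{-M}\big(\|f\|^2+\|\nabla r\|_{C^k}^2\big).
\]
By \eqref{L2}, the last term is $O(\lambda^{-n})$ for every $n$. Since $\mathcal E(T)=0$, Gronwall's lemma and \eqref{ints} give
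\begin{equation}\label{Hk}
\|f\|_{H^k}\le C_{k,n}\lambda^{-n}\qquad\text{for every }n.
\end{equation}
There is $\lambda_k$ such that this strictly improves the assumption $\|f\|_{H^k}\le\nu^{2k+1}$ wherever $\lambda\ge\lambda_k$.

\emph{Step 3. The support.} In \eqref{feq}, the field $\nabla^\perp P$ is tangent to circles. The remaining velocity is bounded by $C(\|f\|_{H^4}+\|\nabla r\|_\infty)\le C_n\lambda^{-n}$. Hence $\Theta_i+f_i$ stays supported in the disk of radius $1+C\lambda^{-1}$.

\emph{Step 4. Conclusion.} If $\lambda_0$ is large, Steps 1--3 with $k=4$ strictly improve \eqref{boot}. By continuity and the local theory, the solution exists and satisfies \eqref{boot} on $[T_0,T]$.

For $k>4$, Step 2 and continuity prove \eqref{Hk} where $\lambda\ge\lambda_k$. The remaining time interval has length at most $\lambda_k^4$. There \eqref{Hk} follows from \eqref{local}, after enlarging $C_{k,n}$.

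These bounds are uniform in $T$, and the equation bounds the time derivatives. By the Arzel\`a--Ascoli theorem, the solutions converge in $C^\infty_{\mathrm{loc}}$ along a sequence $T\to\infty$. The limit has all the stated properties.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thmE}:}
Take $\ep=1$ and $Y_i(t)=p_i+tW_i$. The clusters have distinct velocities, and $d_*=d_{\mathfrak c}+3$. Hence there is $A$ such that the unit ball about $Y(t)$ lies in $\cD_t$ for all large $t$. By Lemma \ref{lemExp}, $|\dot Y-V(Y)|_t\le Ct^{-\beta}$.

For large $T_0$, Lemma \ref{lemODE}(ii) gives a trajectory $X^*=Y+O(t^{1-\beta})$. Let $\theta$ be the corresponding solution from Proposition \ref{propG}. Then $X=Y+O(t^{1-\beta})$. Since $|\varphi_i-\id|\le\frac1{20}$, assertion (i) follows from \eqref{conc} when $T_0$ is large.

The data $(K_{ii'},e)$ at $X(t)$ differ by $O(t^{1-\beta})$ from the data $(K_{ii'},0)$ that define $Q_i$. Therefore $\omega_i=Q_i+O(t^{1-\beta})$, and (ii) follows from \eqref{conc}.\qed

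\medskip
\noindent{\bf Proof of Theorem \ref{thmP}:}
The curve $Z^\ep(t)=\ep^{-1}Z(\ep^\gamma t)$ also solves \eqref{pv}, which we write as $\dot Z^\ep=W^0+U$. There is $A$ such that, for small $\ep$, the ball of radius $2$ about $Z^\ep(t)$ lies in $\cD_t$ for all $t\ge0$.

Consider a pair, and let $D(t)=Z^\ep_i-Z^\ep_{i'}$. By Lemma \ref{lemExp}, $|\dot D|\le C\ep^{\gamma-1}\tau^{-\beta-1}$. So $D$ has a limit $D_\infty$, and $|D-D_\infty|\le C\ep^{-1}\tau^{-\beta}$. The Hessian of $G$ is invertible away from the origin. By \eqref{Wexp} and the inverse function theorem, there is a vector $a_i=O(\ep)$ with
\[
W(D_\infty+a_i)=W^0(D_\infty).
\]
Put $a_{i'}=0$, and put $a_j=0$ for a singleton. Where $|D|$ is comparable to $\ep^{-1}$, the function $W(\cdot+a_i)-W^0$ has gradient $O(\ep^{\gamma+2})$, again by \eqref{Wexp}. Hence
\[
|W(D(t)+a_i)-W^0(D(t))|\le C\ep^{\gamma+1}\tau^{-\beta}.
\]
This error is the same for both members of the pair. With Lemma \ref{lemExp}, it follows that $Y=Z^\ep+a$ satisfies
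\[
|\dot Y-V(Y)|_t\le C\ep^{\gamma+1}\tau^{-\beta},\qquad\int_0^\infty|\dot Y-V(Y)|_t\,dt\le C\ep .
\]

Lemma \ref{lemODE}(ii) gives a trajectory $X^*$ with $|X^*-Z^\ep|\le C\ep$ on $[0,\infty)$. Since $\lambda(0)=\ep^{-1}$, Proposition \ref{propG} applies with $T_0=0$ when $\ep$ is small. Let $\theta$ be the resulting solution. Along it $K$ and $e$ are $O(\ep^\gamma)$, so $\varphi_i=\id+O(\ep^\gamma)$. By \eqref{conc},
\[
\theta_i(Z_i^\ep(t)+\cdot\,,t)=\Theta_i+O(\ep)
\]
uniformly for $t\ge0$, with support in $B_2$. The rescaled function $\theta_\ep(x,t)=\ep^{-2}\theta(x/\ep,t/\ep^\gamma)$ solves \eqref{gsqg} and has the required form.\qed

\section{Uniqueness of multi-dipole solutions}\label{sec4}

In this section $\ep=1$. We denote the solution of Theorem \ref{thmE} by $\theta^\sharp$, and we mark with $\sharp$ the quantities attached to it in the standard frame. The notation $O(t^{-\infty})$ means $O(t^{-n})$ for every $n$.

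\subsection{A frame adapted to the solution}

In the standard frame, Lemma \ref{lemF} would only show that two solutions differ by $O(t^{-\infty})$. We therefore remove the residual along $\theta^\sharp$.

\begin{lemma}\label{lemFr}
There is a frame $\hat\varphi$, defined for large $t$ and $|X-X^\sharp(t)|\le\frac1{10}$, whose embeddings $\hat\Phi$, vector field $\hat V$ and residual $\hat r$ have the following properties.
\begin{itemize}
\item[(i)] At $X=X^\sharp(t)$ we have $\theta_i^\sharp\circ\hat\Phi_i=\Theta_i$ and $\hat V=\dot X^\sharp$.
\item[(ii)] For every $n$,
\[
\|\nabla\hat r(t,X)\|_{C^1(\bar B_{7/4})}\le C_nt^{-n}|X-X^\sharp(t)|,\qquad|\nabla_X(\hat V-V)|\le C_nt^{-n}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We omit the index $i$. Let $a=\cK^\sharp f^\sharp+b^\sharp$, normalized by $a(0)=0$. By \eqref{conc} and Lemma \ref{lemF}(i), $a=O(t^{-\infty})$. Take $\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_{15/8}$. Let $\mathsf U(t,t')$ and $\mathsf U_0(t,t')$ be the flows on $\bar B_2$, from time $t'$ to time $t$, with stream functions $P^\sharp+\eta a$ and $P^\sharp$ respectively. By \eqref{feq}, $\mathsf U$ transports $\Theta+f^\sharp$.

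The map $\mathsf U_0(T,t)$ rotates each circle by the angle $\int_t^T\Omega_{P^\sharp}$, so its $C^k$ norm is at most $C_kT^k$. As a function of $T$, the map $\mathsf U_0(t,T)\circ\mathsf U(T,t)$ is the flow with stream function
\[
(\eta a)(T)\circ\mathsf U_0(T,t)=O(T^{-\infty}).
\]
It therefore converges in $C^\infty$ as $T\to\infty$, and so does its inverse. We obtain area-preserving diffeomorphisms of $\bar B_2$,
\[
\Xi(t)=\lim_{T\to\infty}\mathsf U(t,T)\circ\mathsf U_0(T,t)=\id+O(t^{-\infty}).
\]
Since $\mathsf U_0$ preserves $\Theta$, and $f^\sharp(T)\to0$ uniformly,
\begin{equation}\label{Xi}
(\Theta+f^\sharp(t))\circ\Xi(t)=\Theta .
\end{equation}
The relation $\Xi(t)=\mathsf U(t,t')\circ\Xi(t')\circ\mathsf U_0(t',t)$ shows that $\dot\Xi$ has generator $(P^\sharp+\eta a)\circ\Xi-P^\sharp$. In particular, $\dot\Xi=O(t^{-\infty})$.

Define
\[
\hat\varphi(t,X)=\varphi(X)\circ\Xi(t)-\kappa^{-1}\int\big(\varphi(X)\circ\Xi(t)\big)\,\Theta\,dy .
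\]
Then $\hat\varphi-\varphi$ and $\partial_t\hat\varphi$ are $O(t^{-\infty})$, together with all their derivatives in $X$. As $\rho$ is comparable to $t^{-1}$, $\hat\varphi$ is a frame. It also follows that $\hat V-V$ and $\nabla\hat r-\nabla r$ are $O(t^{-\infty})$, together with their derivatives in $X$. By Proposition \ref{propSM}, the same holds for $\nabla\hat r$.

At $X=X^\sharp(t)$, the integral in the definition of $\hat\varphi$ vanishes by \eqref{Xi} and \eqref{orth}. So $\hat\Phi=\Phi^\sharp\circ\Xi$ there, and (i) follows from \eqref{Xi} and the formula for $\dot X$ in the proof of Lemma \ref{lemF}(i).

At the same point, $\chi^{\hat V}$ is the generator of $\frac d{dt}(\Phi^\sharp\circ\Xi)$. Up to constants, we therefore have
\[
\chi^{\hat V}=(\chi^\sharp+P^\sharp+\eta a)\circ\Xi-P^\sharp,\qquad
\hat\cK\Theta=\big(\cK^\sharp(\Theta+f^\sharp)\big)\circ\Xi=(\chi^\sharp+P^\sharp+a)\circ\Xi .
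\]
Hence $\hat r(t,X^\sharp(t))=((1-\eta)a)\circ\Xi$, which vanishes on $\bar B_{7/4}$ for large $t$. The mean value theorem in $X$ gives (ii).
\end{proof}

\subsection{Proof of the uniqueness}

\mbox{}\smallskip

\noindent{\bf Proof of Theorem \ref{thmU}:}
The $i$-th core of $\tilde\theta$ has a constant distribution function, and after translation it converges in $L^1$ to $Q_i$. It is therefore a rearrangement of $\Theta_i$.

Let $X$, $f$, $\xi$ and $\cF$ be the quantities attached to $\tilde\theta$ in the frame of Lemma \ref{lemFr}. The hypotheses give $X-X^\sharp\to0$ and $\|f\|\to0$. For large $t$ they also give $\spt\tilde\theta_i\subset\hat\Phi_i(\bar B_{7/4})$. Thus Lemma \ref{lemF} applies for large $t$, and $\cF\to0$. Put
\[
m(t)=\sup_{t'\ge t}|X(t')-X^\sharp(t')| .
\]
Since $\rho^\gamma$ is integrable in time, we may integrate Lemma \ref{lemF}(iii) backward from infinity. With Lemma \ref{lemFr}(ii), this gives
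\begin{equation}\label{fin}
|\xi(t)|+\|f(t)\|\le C\cF(t)^{1/2}\le Ct^{-3}m(t).
\end{equation}

Now compare $X$ and $X^\sharp$ by Lemma \ref{lemODE}(i), with $T=\infty$. By Lemma \ref{lemFr}(i), the forcing term is
\[
F=\xi+(\hat V-V)(t,X)-(\hat V-V)(t,X^\sharp).
\]
By \eqref{fin} and Lemma \ref{lemFr}(ii), $|F|_t\le Ct^{-2}m(t)$. It follows that $m(t)\le Ct^{-1}m(t)$, so $m(t)=0$ for large $t$. Then \eqref{fin} gives $f=0$. By Lemma \ref{lemFr}(i), $\tilde\theta(t)=\theta^\sharp(t)$ for all large $t$.\qed

\begin{thebibliography}{99}

\bibitem{AJY} K. Abe, I.-J. Jeong and Y. Yao, Stability for multiple Lamb dipoles, preprint, 2025.

\bibitem{Ao} W. Ao, J. D\'avila, M. del Pino, M. Musso and J. Wei, Travelling and rotating solutions to the generalized inviscid surface quasi-geostrophic equation, \emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{Arn} V. I. Arnol'd, On an a priori estimate in the theory of hydrodynamical stability, \emph{Amer. Math. Soc. Transl. Ser. 2} 79 (1969).

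\bibitem{CLQ} D. Cao, S. Lai and G. Qin, Slow traveling-wave solutions for the generalized surface quasi-geostrophic equation, arXiv preprint, January 2023.

\bibitem{CQZZ} D. Cao, G. Qin, W. Zhan and C. Zou, Global solutions for the generalized SQG equation and rearrangements, arXiv:2103.03988.

\bibitem{CCG} \'A. Castro, D. C\'ordoba and J. G\'omez-Serrano, Global smooth solutions for the inviscid SQG equation, \emph{Mem. Amer. Math. Soc.} 266 (2020).

\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual and M. Solera, Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation, arXiv:2502.10274.

\bibitem{CGM} G. Cavallaro, R. Garra and C. Marchioro, Long time localization of modified surface quasi-geostrophic equations, arXiv:2004.11183.

\bibitem{CCCGW} D. Chae, P. Constantin, D. C\'ordoba, F. Gancedo and J. Wu, Generalized surface quasi-geostrophic equations with singular velocities, \emph{Comm. Pure Appl. Math.} 65 (2012).

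\bibitem{CCW} D. Chae, P. Constantin and J. Wu, Inviscid models generalizing the two-dimensional Euler and the surface quasi-geostrophic equations, \emph{Arch. Ration. Mech. Anal.} 202 (2011).

\bibitem{CS} A. Choffrut and V. \v Sver\'ak, Local structure of the set of steady-state solutions to the 2D incompressible Euler equations, \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem{CJY} K. Choi, I.-J. Jeong and Y. Yao, Stability of vortex quadrupoles with odd-odd symmetry, preprint, 2024.

\bibitem{CV} Y. Colin de Verdi\`ere and J. Vey, Le lemme de Morse isochore, \emph{Topology} 18 (1979).

\bibitem{CMT} P. Constantin, A. J. Majda and E. Tabak, Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar, \emph{Nonlinearity} 7 (1994).

\bibitem{DDMP1} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, Global in time vortex configurations for the 2D Euler equations, arXiv:2310.07238.

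\bibitem{DDMP2} J. D\'avila, M. del Pino, M. Musso and S. Parmeshwar, An expanding self-similar vortex configuration for the 2D Euler equations, arXiv:2410.18220.

\bibitem{DDMW} J. D\'avila, M. del Pino, M. Musso and J. Wei, Gluing methods for vortex dynamics in Euler flows, \emph{Arch. Ration. Mech. Anal.} 235 (2020).

\bibitem{GaS} T. Gallay and V. \v Sver\'ak, Arnold's variational principle and its application to the stability of planar vortices, \emph{Anal. PDE} 17 (2024).

\bibitem{Go} L. Godard-Cadillac, Smooth traveling-wave solutions to the inviscid surface quasi-geostrophic equations, \emph{C. R. Math. Acad. Sci. Paris} 359 (2021).

\bibitem{GrS} P. Gravejat and D. Smets, Smooth travelling-wave solutions to the inviscid surface quasi-geostrophic equation, \emph{Int. Math. Res. Not.} (2019).

\bibitem{Ham} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982).

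\bibitem{LMR} M. Lemou, F. M\'ehats and P. Rapha\"el, Orbital stability of spherical galactic models, \emph{Invent. Math.} 187 (2012).

\bibitem{Mac} R. S. MacKay, Slow manifolds, in \emph{Energy Localisation and Transfer}, World Scientific, 2004.

\bibitem{MP} C. Marchioro and M. Pulvirenti, Vortices and localization in Euler flows, \emph{Comm. Math. Phys.} 154 (1993).

\bibitem{Mar} Y. Martel, Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations, \emph{Amer. J. Math.} 127 (2005).

\bibitem{Mer} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{Mey} D. Meyer, Long time confinement of multiple concentrated vortices, arXiv:2506.01477.

\bibitem{MRT} M. Ming, F. Rousset and N. Tzvetkov, Multi-solitons and related solutions for the water-waves system, \emph{SIAM J. Math. Anal.} 47 (2015).

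\bibitem{Ros} M. Rosenzweig, Justification of the point vortex approximation for modified surface quasi-geostrophic equations, arXiv:1905.07351.

\end{thebibliography}

\end{document}
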